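# Fluid–beam and fluid–plate interaction in the energy class: uniqueness, uniform separation, and global existence in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Casanova, Grandmont and Hillairet constructed global weak solutions, with possible contact, for a two-dimensional viscous fluid under an undamped elastic beam. We prove that their solution is unique, stays at a distance from the bottom that is bounded below uniformly in time, and converges exponentially to rest. We also extend their existence theorem to three dimensions and to strings without bending stiffness. For a damped plate in three dimensions, the contact times of our solution form a compact null set. No smallness of the data is assumed.

## 1. The problem and the results

Let $d\in\{1,2\}$, $\mathbb T=(\mathbb R/L\mathbb Z)^d$ and $\Omega_g=\{(x,z)\in\mathbb T\times\mathbb R:0<z<g(x)\}$. The velocity $u=(v,w)\in\mathbb R^d\times\mathbb R$, the pressure $p$ and the height $h$ solve
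$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \operatorname{div}u=0\quad\text{in }\Omega_{h(t)},\\
&u|_{z=0}=0,\qquad u|_{z=h}=(0,h_t),\\
&h_{tt}+Sh-\gamma\Delta h_t=-e_z\cdot(\nabla u+\nabla u^T-pI)|_{z=h}(-\nabla h,1),
\end{aligned}
$$
where $S=\alpha\Delta^2-\beta\Delta$. We assume $\beta,\gamma\ge0$, and $\alpha>0$ except in Theorem 3. The two densities and the viscosity have been set to $1$ by scaling. The energy and dissipation are
$$
E=\tfrac12\int_{\Omega_h}|u|^2+\tfrac12\int_{\mathbb T}(h_t^2+h\,Sh),\qquad
D=\int_{\Omega_h}|\nabla u|^2+\gamma\int_{\mathbb T}|\nabla h_t|^2 .
$$
The mean $\bar h$ of $h$ is conserved.

### Weak solutions

A field $W\in L^2_{\rm loc}(\mathbb T\times\mathbb R)$ is *compatible* with a continuous $g\ge0$ if it is divergence free, vanishes for $z<0$, and equals $(0,\phi(x))$ for $z>g$. We call $\phi$ its *top value*. It is a *test field* for $g$ if, in addition, it is smooth and its horizontal part has compact support in $\Omega_g$. For fields with top values $\xi,\phi$, put
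$$\langle u,W\rangle_g=\int_{\Omega_g}u\cdot W+\int_{\mathbb T}\xi\phi .$$

*Finite-energy data* consist of $h_0\in H^2(\mathbb T)$ with $\min h_0>0$ and a field $u_0$ compatible with $h_0$. The top value of $u_0$ is the initial velocity of the structure. We write $E_0$ for the initial energy.

A *weak solution* satisfies the following on each finite interval $[0,T]$ of its lifespan.

**(i)** $0\le h\in L^\infty H^2\cap W^{1,\infty}L^2$, and $u(t)$ is compatible with $h(t)$ with top value $h_t$. Moreover $E\in L^\infty$, $D\in L^1$, $\nabla u\in L^2(\{z<h\})$, and $\partial_zu\in L^2((0,T)\times\mathbb T\times\mathbb R)$. The last condition expresses no slip.

**(ii)** $h(0)=h_0$, and for almost every $t$,
$$
\begin{aligned}
\langle u(t),W(t)\rangle_{h(t)}-\langle u_0,W(0)\rangle_{h_0}
={}&\int_0^t\!\!\int_{\Omega_h}(u\cdot W_t+u\otimes u:\nabla W-\nabla u:\nabla W)\\
&+\int_0^t\!\!\int_{\mathbb T}(h_t\phi_t-h\,S\phi+\gamma h_t\Delta\phi).
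\end{aligned}\tag{1.1}
$$
Here $W$ is any smooth field, compatible with $h(t)$ at each time, whose horizontal part has compact support in $\{0\le t\le T,\ 0<z<h\}$.

For $d=1$, these are the data and the solutions of [CGH].

### Previous results

**Two dimensions.** Grandmont and Hillairet [GH] obtained global strong solutions without contact for $\gamma>0$. For $\gamma=0$, the main theorem of [CGH] gives a global weak solution, leaving contact and uniqueness open.

Liu [L] recently obtained unique global strong solutions without contact for $\gamma=0$ and data $(u_0,h_0,h_t(0))\in H^1\times H^3\times H^1$. His distance estimate is $\int h^{-1}\le C_1e^{C_2t}$, with constants at the energy level. The resulting lower bound on $h$ tends to zero as $t\to\infty$.

Away from contact, weak–strong uniqueness is proved in [SS]. Continuous dependence and uniqueness for a class of weak solutions of a two-dimensional fluid–beam model appear in [GGP]; I do not use that result and have not compared its hypotheses in detail. Uniqueness before collision for rigid bodies is proved in [GS].

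**Three dimensions.** Weak solutions exist until the first contact [CDEG, G]. Bukal, Kukavica, Li and Muha proved absence of contact under additional regularity assumptions [B1], global existence when $E_0\le c\bar h^2$ [B2], and exponential decay for small data [B3]. For compressible fluids, Trifunović [T] constructed global solutions allowing contact, with $\log h\in L^1$.

### New results

**Theorem 1 (beam).** Let $d=1$ and $\gamma\ge0$. For all finite-energy data there is exactly one global weak solution. Every weak solution on a finite interval with these data coincides with it; no energy inequality is assumed for this. The solution satisfies
$$E(t)+\int_0^tD\le E_0\quad\text{for a.e. }t,\tag{1.2}$$
and
$$\inf_{t\ge0,\ x\in\mathbb T}h(t,x)\ge c>0,\qquad E(t)\le Ce^{-ct}\quad\text{for a.e. }t.$$
The constants depend only on the coefficients, $L$, $\bar h$, and upper bounds for $E_0$ and $\int h_0^{-1}$.

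**Theorem 2 (plate).** Let $d=2$ and $\gamma\ge0$. For all finite-energy data there is a global weak solution satisfying (1.2) and the following.

(a) For every $t$, $\int|\log h(t)|\le C(1+\sqrt t)$. In particular the contact set has zero area at every time.

(b) If $\gamma>0$, then
$$\sup_{t\ge0}\int h(t)^{-1}+\int_0^\infty\!\!\int|\nabla^3h|^2<\infty,\qquad E(t)\le Ce^{-ct}\quad\text{for a.e. }t.$$
Moreover, $\{t:\min h(t)=0\}$ is a compact subset of $(0,\infty)$ of measure zero.

**Theorem 3 (string).** Let $d=1$, $\alpha=0$, $\beta>0$ and $\gamma\ge0$, and replace $H^2$ by $H^1$ in the definitions. For all finite-energy data there is a global weak solution satisfying (1.2).

In Theorems 2 and 3, I claim neither uniqueness nor absence of contact at all times.

The distance estimates use the test field of [GH]. Regularizing that field at a height-dependent length is an idea found in [L], which uses a second-order equation and the length $h^{2/3}$. We use a fourth-order equation and the length $h^{3/4}$. This removes the Gronwall argument and gives a bound uniform in time. Uniqueness rests on gaining half a time derivative for every weak solution, by a Fourier method in the spirit of J.-L. Lions.

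**Notation.** We write $\|\cdot\|$ and $\|\cdot\|_p$ for the spatial $L^2$ and $L^p$ norms. For $\mathbb R^d$-valued $\Psi$, put $\operatorname{Curl}\Psi=(\partial_z\Psi,-\operatorname{div}_x\Psi)$. Every compatible field is $\operatorname{Curl}\Psi$, where $\Psi$ is the integral from $0$ to $z$ of its horizontal part.

## 2. A priori estimates

We use the following published result.

**Theorem GH** ([GH, Theorem 1]). Let $d=1$, $\alpha,\gamma>0$ and $\beta\ge0$. Suppose finite-energy data satisfy the no-slip conditions and $(u_0,h_0,h_t(0))\in H^1\times H^3\times H^1$. Then there is a global strong solution with $h>0$. On finite intervals, $h\in H^2L^2\cap L^2H^4$, and $\partial_tu,\nabla^2u,\nabla p$ are square integrable.

These solutions satisfy $E'+D=0$ and
$$
\int_{\Omega_h}\big[(\partial_tu+u\cdot\nabla u)\cdot W+\nabla u:\nabla W\big]+\int_{\mathbb T}(h_{tt}+Sh-\gamma\Delta h_t)\phi=0\tag{2.1}
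$$
for divergence-free $W\in H^1(\Omega_h)$ with traces $0$ at the bottom and $(0,\phi)$ at the top; see [CGH, Remark 1].

In this section, $(u,h)$ is such a solution if $d=1$. If $d=2$, it is a smooth pair with $h>0$ that satisfies incompressibility, no slip, $E'+D=0$, and (2.1) for the particular field used below. Implicit constants depend on the coefficients, $L$, $\bar h$ and a bound for $E_0$. They do not depend on $t$ or $\min h$. In particular $h\lesssim1$.

Put $q=\int_0^hv\,dz$. Incompressibility and Poincaré's inequality on vertical segments give
$$
h_t=-\operatorname{div}q,\qquad \int\frac{|q|^2}{h^3}+\int\frac{h_t^2}{h}+\int_{\Omega_h}\frac{|u|^2}{h^2}\lesssim D,\qquad
\frac d{dt}\int\frac1h=2\int\frac{q\cdot\nabla h}{h^3}.\tag{2.2}
$$
Set $A=|\nabla h|^2/h$ and $\Lambda=A+|\nabla^2h|$. For $p>1$,
$$\int A^p=\frac1{p-1}\int h^{1-p}\operatorname{div}(|\nabla h|^{2p-2}\nabla h)\le C_p\int A^{p-1}|\nabla^2h|.$$
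This gives the Lions–Villani inequality
$$\|\Lambda\|_p\le C_p\|\nabla^2h\|_p.\tag{2.3}$$

Given $Q(t,x)\in\mathbb R^d$, define
$$\chi(s)=3s^2-2s^3,\quad \Psi=Q\chi(z/h),\quad W=\operatorname{Curl}\Psi,\quad\phi=-\operatorname{div}Q,\quad I=\langle u,W\rangle_h .$$
In $\Omega_h$ we have
$$
\begin{gathered}
|W|\lesssim|\nabla Q|+\frac{|Q|(1+|\nabla h|)}h,\qquad |\Psi_t|\lesssim|Q_t|+\frac{|Q||h_t|}h,\\
|\nabla_x^2\Psi|\lesssim|\nabla^2Q|+\frac{|\nabla Q||\nabla h|+|Q|\Lambda}h .
\end{gathered}\tag{2.4}
$$

**Lemma 4.** If (2.1) holds for this $W$, then
$$\Big|\frac{dI}{dt}+12\int\frac{q\cdot Q}{h^3}+\int\phi\,Sh\Big|\lesssim\mathrm{Err},$$
where
$$
\mathrm{Err}=\sqrt D\,\big(\|\nabla_x^2\Psi\|+\|\Psi_t\|+\big\||u||W|\big\|+\|\nabla\phi\|\big)+\int h_t^2|\phi|+\int|h_t||\nabla h||Q_t|+\Big|\int h_t\operatorname{div}Q_t\Big| .
$$

*Proof.* The transport formula gives
$$\int_{\Omega_h}\partial_tu\cdot W+\int h_{tt}\phi=\frac{dI}{dt}-\int_{\Omega_h}u\cdot W_t-\int h_t^2\phi+\int h_t\operatorname{div}Q_t .$$
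Since $\Psi_t=Q_t$ on $z=h$, integration by parts gives
$$\int_{\Omega_h}u\cdot W_t=\int_{\Omega_h}(\nabla_xw-\partial_zv)\cdot\Psi_t+\int h_t\nabla h\cdot Q_t .$$

In the viscous term, $\int\partial_zv\cdot\partial_z^2\Psi=12\int q\cdot Q/h^3$, because $\chi'''=-12$. Since $v\in H^1_0(\Omega_h)$, we have $\int\partial_iv_j\,\partial_zf=\int\partial_zv_j\,\partial_if$ for all $f\in H^1(\Omega_h)$. Apply this to the components $f$ of $\nabla_x\Psi$, and use $\partial_zw=-\operatorname{div}_xv$. All remaining viscous terms are then $O(\sqrt D\,\|\nabla_x^2\Psi\|)$. The convection and damping terms are bounded by Cauchy–Schwarz. ∎

We will also use the following observation:
$$\text{if } |J|\le CE\ \text{ and }\ J'+cE\le CD,\ \text{ then }\ E(t)\le 3E_0e^{-c't}.\tag{2.5}$$
It follows by differentiating $E+aJ$ for a small constant $a>0$.

### The beam

**Proposition 5.** Let $d=1$. Uniformly for $\gamma$ in bounded subsets of $(0,\infty)$,
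$$\sup_t\int h^{-1}\le\int h_0^{-1}+C.$$
Moreover $h\ge c$ and $E\le Ce^{-ct}$, with constants depending also on a bound for $\int h_0^{-1}$.

*Proof.* Primes now denote $x$-derivatives. The function $(h'^3/h)'=3Ah''-A^2$ is bounded in $L^1$, and $h'$ vanishes somewhere. Hence, as in [L],
$$|h'|\lesssim h^{1/3}\lesssim h^{1/4}.\tag{2.6}$$

Let $\ell=\delta h^{3/4}$ with $\delta$ small, so that $|\ell'|\lesssim\delta$. On each interval $[x,x+\ell(x)]$, the function $\ell$ is comparable to $\ell(x)$. Cover a period by successive such intervals and rescale the usual interpolation inequalities. For each fixed $a$, with constants independent of $\delta$, we obtain
$$
\|\ell^{a+1}f'\|\lesssim\|\ell^{a+2}f''\|+\|\ell^af\|,\qquad
\|\ell^{a+1/2}f\|_\infty\lesssim\|\ell^{a+1}f'\|+\|\ell^af\|.\tag{2.7}
$$
Define $Q$, $R$ and $K$ by
$$\ell^4Q''''+Q=h',\qquad R=h'-Q,\qquad K=\|Q''\|^2+\|\ell^{-2}R\|^2.$$
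After division by $\ell^4$, the equation is uniquely solvable by Lax–Milgram. Since $h\in C^1_tH^1$, we have $Q\in C^1_tH^4$.

*Step 1: bounds by the energy.* Multiplication by $-Q''$ gives
$$\int h''Q'=\|\ell^2Q'''\|^2+\|Q'\|^2+4\int\ell^3\ell'Q'''Q''\ge\tfrac12\big(\|\ell^2Q'''\|^2+\|Q'\|^2\big)$$
for small $\delta$, by (2.7) with $f=Q'$ and $a=0$. Thus $\|\ell^2Q'''\|+\|Q'\|+\|R'\|\lesssim1$. Next,
$$\|R/\ell\|^2=\int\ell^2RQ''''=-\int(R'+2\ell'R/\ell)\,\ell^2Q''',$$
so $\|R/\ell\|\lesssim1$. Consequently $\|Q\|_\infty\lesssim1$ and $\int Q^2/h\le2\int(A+R^2/h)\lesssim1$. By (2.4), $|I|\lesssim1$. Finally,
$$\int\phi\,Sh=\alpha\int(Q+R)Q''''+\beta\int h''Q'\ge\alpha K.\tag{2.8}$$

*Step 2: the time derivative.* Put $y=\ell^2Q_t$ and $\|y\|_*^2=\|y''\|^2+\|\ell^{-2}y\|^2$. By (2.7),
$$\|y'/\ell\|\lesssim\|y\|_*,\qquad |y|\lesssim\delta^{3/2}h^{9/8}\|y\|_* .$$
Since $|h'|/h\lesssim\delta/\ell$, it follows that
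$$
\|\ell^{\mp2}(\ell^{\pm2}y)''-y''\|\lesssim\Big\|\frac{h'y'}h\Big\|+\Big\|\frac{h'^2y}{h^2}\Big\|+\|h''\|\Big\|\frac yh\Big\|_\infty\lesssim\delta\|y\|_* .\tag{2.9}
$$
Differentiating $Q''''=\ell^{-4}R$ in time gives
$$Q_t''''+\ell^{-4}Q_t=-\ell^{-4}(q''+3h_tR/h).$$
Multiply by $\ell^2y$, integrate by parts twice, and use (2.9). For small $\delta$,
$$\tfrac12\|y\|_*^2\le2\|\ell^{-2}q\|\,\|y\|_*+3\|y/h\|_\infty\|h_t\|\,\|\ell^{-2}R\| .$$
Now fix $\delta$. By (2.2) and (2.9),
$$\|Q_t\|+\|h^{3/2}Q_t''\|\lesssim\sqrt D+\sqrt K.\tag{2.10}$$

*Step 3: $\|Q^2/h\|_\infty\lesssim K$.* Since $\int Q=-\int R$, we have $\|Q\|_{W^{1,\infty}}+\|h'\|\lesssim\sqrt K$. If $K$ is below a fixed small constant, then $h\ge\bar h/2$ and the claim follows.

Otherwise $\sqrt K\lesssim K$. Using $\|R/h\|\lesssim\sqrt K$, we get
$$\|R^2/h\|_\infty\lesssim\int\Big(\frac{R^2}h+\frac{|RR'|}h+\frac{R^2|h'|}{h^2}\Big)\lesssim K .$$
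At a positive maximum of $Q^2/h$ we have $2Q'=Q(Q+R)/h$. At that point, $Q^2/h\le4|Q'|+R^2/h\lesssim K$.

*Step 4: separation.* The preceding steps and (2.2)–(2.4) give
$$
\begin{aligned}
\|\Psi_{xx}\|^2+\|\phi'\|^2&\lesssim\int\Big(Q''^2+Q'^2A+\frac{Q^2}h\Lambda^2\Big)\lesssim K,\\
\|\Psi_t\|^2&\lesssim\|Q_t\|^2+\int h_t^2/h\lesssim D+K,\\
\big\||u||W|\big\|&\lesssim\|u/h\|+\|Q'\|_\infty\|u\|\lesssim\sqrt D+\sqrt K .
\end{aligned}
$$
Also $\int h_t^2|\phi|\lesssim\sqrt{DK}$ and $\int h_tQ_t'=\int qQ_t''$. By (2.10), $\mathrm{Err}\lesssim D+\sqrt{DK}$. Furthermore,
$$12\int\frac{qQ}{h^3}=6\frac d{dt}\int\frac1h-12\int\frac{qR}{h^3},\qquad \Big|\int\frac{qR}{h^3}\Big|\lesssim\sqrt{DK}.$$
Lemma 4 and (2.8) therefore yield
$$\frac d{dt}\Big(I+6\int\frac1h\Big)+\frac\alpha2K\le CD .$$
Since $|I|\lesssim1$ and $\int_0^\infty D\le E_0$, the first assertion follows.

By (2.6), $h^{2/3}$ is uniformly Lipschitz. So $h\le2\min h$ on an interval of length $\gtrsim(\min h)^{2/3}$. Hence $(\min h)^{-1/3}\lesssim\int h^{-1}$, which gives $h\ge c$.

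*Step 5: decay.* Constants may now depend on this lower bound. Apply Lemma 4 again, with $Q$ the mean-zero primitive of $\bar h-h$. Then $\phi=h-\bar h$, $\|Q\|_{H^3}\lesssim\|h''\|$ and $\|Q_t\|_{H^1}\lesssim\sqrt D$. Thus $|I|\lesssim E$ and
$$\frac{dI}{dt}+\alpha\|h''\|^2\le C\big(D+\sqrt D\,\|h''\|\big).$$
Since $E\lesssim D+\|h''\|^2$, (2.5) applies. ∎

### The plate

**Proposition 6.** Let $d=2$ and $\gamma>0$. Replace $S$ by $S+\varepsilon\Delta^4$, $\varepsilon\ge0$, in both the equation and $E$. Assume (2.1) holds for $Q=\nabla h$. Then
$$\int|\log h(t)|\le C(1+\sqrt t),\tag{2.11}$$
$$\int h(t)^{-1}+\int_0^t\|\nabla^3h\|^2\le C,\qquad E(t)\le Ce^{-ct}.\tag{2.12}$$
The constants depend on a bound for $\int h_0^{-1}$ but not on $\varepsilon$. The constant in (2.11) is independent of $\gamma$. Those in (2.12) are locally uniform in $\gamma>0$.

*Proof.* By (2.2) and (2.3),
$$\Big|\frac d{dt}\int\log h\Big|=\Big|\int\frac{q\cdot\nabla h}{h^2}\Big|\lesssim\sqrt D\,\|A\|_1^{1/2}\lesssim\sqrt D.$$
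Together with $h\lesssim1$, this proves (2.11).

Take $Q=\nabla h$ and $K=\|\nabla^3h\|^2$. By (2.3) and Ladyzhenskaya's inequality, $\|\Lambda\|\lesssim1$ and $\|\Lambda\|_4^2\lesssim\min(K,\sqrt K)$. Since $\gamma>0$, we have $\|h_t\|_{H^1}^2\lesssim D$. Thus (2.4) gives
$$
\begin{gathered}
\|W\|^2\lesssim\int(A+\Lambda^2)\lesssim1,\qquad
\|\nabla_x^2\Psi\|^2\lesssim K+\int A\Lambda^2\lesssim K,\\
\|\Psi_t\|^2\lesssim D+\|A\|\,\|h_t\|_4^2\lesssim D .
\end{gathered}
$$
The last three terms of $\mathrm{Err}$ are $O(D)$, by $H^1(\mathbb T)\subset L^4(\mathbb T)$.

For the convection term, consider the extended velocity on a fixed slab containing $\Omega_h$. There $\|u\|_{H^1}^2\lesssim D$. The function $u^*=\sup_z|u|$ satisfies $\|u^*\|_4^4\le4\|u\|_6^3\|\partial_zu\|\lesssim D^2$. Using Ladyzhenskaya's inequality on horizontal planes, we obtain
$$
\big\||u||W|\big\|^2\lesssim\int_{\Omega_h}|u|^2\Big(\frac Ah+\Lambda^2\Big)\lesssim\|u^*\|_4^2\|A\|+\|u\|\,\|u\|_{H^1}\|\Lambda\|_4^2\lesssim D+\sqrt{DK}.
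$$

Put $J=I+6\int(h^{-1}-\bar h^{-1})$. Lemma 4 and Young's inequality give
$$J'+\tfrac\alpha2K+\varepsilon\|\nabla\Delta^2h\|^2\le CD .$$
Since $|I|\lesssim1$, this proves the first part of (2.12) and shows that $J$ is bounded.

When $E$ is small, $h\ge\bar h/2$. Then $|J|\lesssim E$, because $\int(h^{-1}-\bar h^{-1})=\int(h-\bar h)^2/(\bar h^2h)$. As $J$ is bounded, $|J|\le CE$ holds at all times. Finally $E\lesssim D+K+\varepsilon\|\nabla\Delta^2h\|^2$, so (2.5) applies. ∎

## 3. Existence

Fix a slab $\mathcal B=\mathbb T\times(-1,z_*)$, where $z_*-1$ exceeds all heights under consideration. The two lemmas below also cover the string.

**Lemma 7.** Let $g\ge0$ belong to $H^2$ if $d=2$, or to $H^1$ if $d=1$. Let $F$ be compatible with $g$, and assume $\min g>0$ or $\partial_zF\in L^2(\mathcal B)$. Then $F$ is an $L^2(\mathcal B)$-limit of test fields for $g$.

*Proof.* Write $F=\operatorname{Curl}\Psi$. Suppose first that $Z=\{g=0\}$ is nonempty, and let $\rho(x)=\operatorname{dist}(x,Z)$. Then
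$$|\Psi|\le g^{3/2}e,\qquad e(x)=\|\partial_zF(x,\cdot)\|\in L^2(\mathbb T).$$

We claim that $\Psi/\rho\in L^2(\mathcal B\cap\{\rho>0\})$. If $d=2$, this follows from $g\lesssim\rho^{3/4}$. If $d=1$, then $g\lesssim\rho^{1/2}$, and $x\mapsto\Psi(x,\cdot)$ belongs to $H^1(\mathbb T;L^2)$. This function vanishes at each $x_0\in Z$, since otherwise $e\gtrsim|x-x_0|^{-3/4}$ near $x_0$. Hardy's inequality on the components of $\mathbb T\setminus Z$ proves the claim.

Let $\theta_\delta(x)$ vanish for $\rho\le\delta$, equal $1$ for $\rho\ge2\delta$, and satisfy $|\nabla\theta_\delta|\le1/\delta$. By the claim, $\nabla\theta_\delta\cdot\Psi\to0$ in $L^2$, so $\operatorname{Curl}(\theta_\delta\Psi)$ converges in $L^2$. Its limit is $F$, because $\theta_\delta\Psi\to\Psi$.

In all cases, we may therefore assume $g\ge c>0$ on the horizontal projection of the support of $\Psi$. For $a>0$, the $z$-derivative of $\Psi(x,(1+a)z-ac/2)$ has compact support in $\Omega_g$. Mollify this potential and let $a\to0$. ∎

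**Lemma 8.** Let $(u_n,h_n)$ satisfy (i) on $[0,T]$. Assume that $\bar h_n$, $\|E_n\|_{L^\infty}$ and $\|D_n\|_{L^1}$ are bounded. Along a subsequence, $h_n\to h$ uniformly, $u_n\rightharpoonup u$ weakly-$*$ in $L^\infty L^2(\mathcal B)$, and $1_{z<h_n}\nabla u_n\rightharpoonup1_{z<h}\nabla u$ in $L^2$. The limit satisfies (i).

Suppose also that, for almost every $t$,
$$\langle u_n(t),W\rangle_{h_n(t)}\to\langle u(t),W\rangle_{h(t)}\quad\text{for all test fields $W$ for }h(t).\tag{3.1}$$
Then $u_n\to u$ in $L^2(0,T;L^2(\mathcal B))$.

*Proof.* The first part follows from Arzelà–Ascoli, weak compactness and $\|\partial_zu_n\|^2\le D_n$.

Fix $t$ outside a null set, and a subsequence along which $D_n(t)$ is bounded. Choose a smooth $g$ with $h(t)-2\delta<g<h(t)-\delta$. For large $n$, the fields $u_n(t)$ are bounded in $H^1(\{-1<z<g\})$. By Rellich's theorem and compactness of the trace, the fields $u_n(t,x,\min(z,g(x)))$ are precompact in $L^2(\mathcal B)$. They differ from $u_n(t)$ by $O(\sqrt{\delta D_n(t)})$. Since $\delta$ is arbitrary, $u_n(t)$ is precompact.

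If $\tilde u$ is a limit point, then $F=\tilde u-u(t)$ satisfies the hypotheses of Lemma 7. By (3.1) it is orthogonal to all test fields, so $F=0$.

Thus $1_{\{D_n\le R\}}\|u_n-u\|^2\to0$ for almost every $t$, for each $R$. These functions are uniformly bounded, and $|\{D_n>R\}|\le C/R$. Apply dominated convergence and let $R\to\infty$. ∎

**Corollary 9.** Suppose the pairs in the first part of Lemma 8 are weak solutions, for constant-coefficient operators $S_n$ and constants $\gamma_n$ converging coefficientwise to $S$ and $\gamma$. Suppose their initial heights converge uniformly and their initial velocities converge in $L^2(\mathcal B)$. Then the limit is a weak solution.

*Proof.* Let $W$ be a test field for $h(t)$ for all $t$ in a closed interval with rational endpoints. For large $n$ it is also one for $h_n(t)$. By (1.1), the functions $\langle u_n,W\rangle_{h_n}$ have derivatives bounded in $L^2$ on that interval. Their continuous representatives therefore converge uniformly to their weak limit $\langle u,W\rangle_h$.

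Choose a countable $L^2$-dense family of such $W$ for each rational interval. This gives (3.1). The strong convergence from Lemma 8 then allows passage to the limit in every term of (1.1). ∎

### Approximate data

By Lemma 7, there are test fields $u_{0,n}$ for $h_0$ that converge to $u_0$. Choose positive Fourier truncations $h_{0,n}\to h_0$ for which $u_{0,n}$ is still a test field. Then choose $\varepsilon_n\downarrow0$ with $\varepsilon_n\|h_{0,n}\|_{H^4}^2\to0$, and put $\gamma_n=\gamma+\varepsilon_n$.

In each construction below, the initial energies tend to $E_0$. Hence (1.2) follows by lower semicontinuity. A diagonal argument gives a solution on $[0,\infty)$.

### Existence in Theorems 1 and 3

Apply Theorem GH with these data and damping $\gamma_n$. For the string, use bending coefficient $\varepsilon_n$. Corollary 9 gives a global weak solution, which proves Theorem 3. For the beam, the bounds of Proposition 5 are uniform in $n$ and pass to the limit. This proves Theorem 1 except for uniqueness.

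### Proof of Theorem 2

Fix $n$, and use the operator $S+\varepsilon_n\Delta^4$ and damping $\gamma_n$.

*Galerkin solutions.* Let $\mathcal V_N$ consist of the $\mathbb R^2$-valued functions $\psi(x,s)$ that are trigonometric polynomials in $x$ and polynomials in $s$, of degrees at most $N$, and satisfy
$$\psi(x,0)=\psi_s(x,0)=\psi_s(x,1)=0.$$
Put $\mathcal C_g\psi=\operatorname{Curl}[\psi(x,z/g)]$ in $\Omega_g$, extended to a compatible field.

For a general $\psi$ with these boundary values, write $\psi=\chi(s)\psi(x,1)+\psi^0$. Define $\Pi_N\psi\in\mathcal V_N$ by truncating the Fourier series in $x$ and projecting $\psi^0$, orthogonally in $H_0^2(0,1)$, onto the polynomials of degree at most $N$ in that space. A test field $\operatorname{Curl}\Psi$ for a positive $g\in C^2$ equals $\mathcal C_g\psi$ with $\psi=\Psi(x,sg)$, and it is the $L^2$-limit of $\mathcal C_g\Pi_N\psi$.

For large $N$, seek $u_N=\mathcal C_{h_N}\psi_N$ with
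$$\psi_N(t)\in\mathcal V_N,\qquad \partial_th_N=-\operatorname{div}\psi_N(\cdot,1),$$
such that (2.1) holds for all $W\in\mathcal C_{h_N}\mathcal V_N$. The data are $h_{0,n}$ and the above projection of $u_{0,n}$. While $h_N>0$, this is a smooth finite-dimensional ODE. Indeed $\mathcal C_{h_N}$ is injective, so the mass matrix is positive definite. Testing with $u_N$ gives $E'+D=0$.

The height $h_N$ is a trigonometric polynomial of degree at most $N$. Hence $\chi(s)\nabla h_N\in\mathcal V_N$, and **Proposition 6 applies to the Galerkin solution itself**.

The energy bounds $h_N$ in $H^4\subset C^2$. If $x_0$ is a minimum point, then $h_N\le\min h_N+C_n|x-x_0|^2$. Since $|x|^{-2}$ is not locally integrable in the plane, (2.12) gives $h_N\ge c_n>0$, uniformly in $N$ and $t$. The ODE solution is therefore global.

*The limit $N\to\infty$.* Extract a subsequence as in Lemma 8. On finite intervals, we also have $h_N\to h$ in $C_tC^2$, with $\partial_th_N$ bounded in $L^2H^1$ and $u_N$ bounded in $L^2H^1(\mathcal B)$.

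By the transport formula, the Galerkin solutions satisfy (1.1) for $W=\mathcal C_{h_N}\psi$, whenever $\psi\in H^1(0,T;\mathcal V_N)$. For fixed $\psi\in\bigcup_N\mathcal V_N$, the functions $\langle u_N,\mathcal C_{h_N}\psi\rangle_{h_N}$ therefore have derivatives bounded in $L^2$. They converge uniformly, and density gives (3.1). So $u_N\to u$ in $L^2L^2$, and by interpolation in $L^2L^4$.

Let $W=\operatorname{Curl}\Psi$ be allowed in (ii) for $h$, and put $\psi=\Psi(t,x,sh)$. Then $\psi|_{s=1}$ is smooth, and
$$\psi^0\in C_tH^2_x(H^2_0(0,1))\cap H^1_tH^1_x(H^2_0(0,1)).$$
The projections converge in these spaces. Put $W_N=\mathcal C_{h_N}\Pi_N\psi$. After multiplication by the indicators of the fluid domains, $W_N$ and $\nabla W_N$ converge to $W$ and $\nabla W$ in $C_tL^2$, and $\partial_tW_N\rightharpoonup\partial_tW$ in $L^2L^2$. The top values converge smoothly. Thus (1.1) passes to the limit.

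*The limit $n\to\infty$.* Corollary 9 gives a weak solution of the original problem. By Fatou's lemma and lower semicontinuity, it inherits (2.11), and also (2.12) if $\gamma>0$.

*Contact times.* Let $\gamma>0$. The set of contact times is closed and does not contain $0$. It is bounded because $\|h-\bar h\|_\infty\to0$.

For almost every $t$, $g=h(t)$ belongs to $H^3$. If $g(x_0)=0$, then $\nabla g(x_0)=0$. For small $r=|x-x_0|$, Cauchy–Schwarz on the Fourier series gives
$$g(x)\lesssim\sum_k|g_k|\min(|k|^2r^2,|k|r)\lesssim\|g\|_{H^3}\,r^2\sqrt{\log(1/r)} .$$
This forces $\int g^{-1}=\infty$, contradicting (2.12). ∎

## 4. Uniqueness for the beam

Now $d=1$ and $\alpha>0$. Constants may depend on the solutions being compared. They are independent of the parameters $T$ and $\sigma$ below, unless stated otherwise.

### 4.1 The equation on a fixed strip

Let $\Omega=\mathbb T\times(0,1)$, with vertical variable $s$, and put $B\Phi=\Phi_2|_{s=1}$. Let $V$ be the space of divergence-free $\Phi\in H^1(\Omega)$ with $\Phi|_{s=0}=0$, $\Phi_1|_{s=1}=0$ and
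$$\|\Phi\|_V^2=\|\nabla\Phi\|^2+\gamma\|\partial_xB\Phi\|^2<\infty.$$
With $X=L^\infty_xL^2_s$, we have $\|\Phi\|_X^2+\|\Phi\|_4^2\lesssim\|\Phi\|\,\|\Phi\|_V$.

For $k\in\frac{2\pi}L\mathbb Z$, put
$$\nu_k=|k|+\gamma k^2,\qquad\kappa_k=(\alpha k^4+\beta k^2)^{1/2},\qquad\text{so that}\quad \nu_k\lesssim\kappa_k\lesssim|k|\nu_k .$$
Fix a smooth $\vartheta$ equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. For mean-zero $\phi$, define
$$\mathcal R\phi=-\operatorname{Curl}\sum_{k\ne0}\frac{\phi_k}{ik}e^{ikx}\,\vartheta\big((1+|k|)(1-s)\big).$$
Then $B\mathcal R\phi=\phi$. Direct computation and the trace theorem give
$$
\|\mathcal R\phi\|^2\lesssim\sum\frac{|\phi_k|^2}{|k|},\qquad\|\mathcal R\phi\|_V^2\lesssim\sum\nu_k|\phi_k|^2,\qquad\sum\nu_k|(B\Phi)_k|^2\lesssim\|\Phi\|_V^2.\tag{4.1}
$$

Test fields for the height $1$ are dense in $V_2=\{\Phi\in V:B\Phi\in H^2\}$, with its natural norm. To see this, truncate the Fourier series in $x$, and subtract $\vartheta(1-s)\Psi(x,1)$ from the potential $\Psi$. The remaining Fourier coefficients lie in $H_0^2(0,1)$.

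For $g>0$, the Piola transform is
$$(P_g\Phi)(x,sg)=\big(\Phi_1/g,\ \Phi_2+sg_x\Phi_1/g\big)(x,s).$$
Writing $u=(v,w)=P_gU$, $\tilde u=P_g\tilde U$ and $W=P_g\Phi$, define
$$
\begin{aligned}
(M_gU,\Phi)&=\int_{\Omega_g}u\cdot W,& a_g(U,\Phi)&=\int_{\Omega_g}\nabla u:\nabla W+\gamma(\partial_xBU,\partial_xB\Phi),\\
b_g(U,\tilde U,\Phi)&=\int_{\Omega_g}u\otimes\tilde u:\nabla W,& c_g(\xi,U,\Phi)&=\int_{\Omega_g}(v_z-w_x)\frac zg\,\xi\,W_1 .
\end{aligned}
$$

Let $g$ range over a bounded subset of $H^2$ with $g\ge c>0$. The matrix $M_g$ is symmetric, uniformly positive definite, and a smooth function of $(s,g,g_x)$. The pullback of $\nabla P_g\Phi$ has the form $A_1\nabla\Phi+(A_2+g_{xx}A_3)\Phi$, with each $A_j$ smooth in $(s,g,g_x)$. The inverse transform has the same structure.

Since $\|g_{xx}\Phi\|\le\|g_{xx}\|\,\|\Phi\|_X$, the form $a_g$ is coercive on $V$, and
$$
|a_g|\lesssim\|U\|_V\|\Phi\|_V,\qquad|b_g|\lesssim\|U\|_4\|\tilde U\|_4\|\Phi\|_V,\qquad|c_g|\lesssim\|\xi\|_4\|U\|_V\|\Phi\|_4.\tag{4.2}
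$$
The differences of these forms at $g$ and $\tilde g$ obey the same bounds with an extra factor $\|g-\tilde g\|_{H^2}$. We also have $|c_g|\lesssim\|\xi\|\,\|U\|_V\|\Phi\|_X$ and
$$
|(a_g-a_{\tilde g})(U,\Phi)|\lesssim\|g-\tilde g\|_{C^1}\|U\|_V\|\Phi\|_V+\|U\|_X\|\Phi\|_V+\|U\|_V\|\Phi\|_X.\tag{4.3}
$$

Let $(u,h)$ be any weak solution, on an initial interval where $h\ge c$. Then $h\in C_tC^1$, and $U=P_h^{-1}u$ satisfies
$$U\in L^\infty L^2\cap L^2V\subset L^4L^4\cap L^4X,\qquad h_t=BU\in L^\infty L^2\cap L^2H^{1/2}\subset L^4H^{1/4}\subset L^4L^4 .$$
For every $\Phi\in V_2$,
$$
\frac d{dt}\big[(M_hU,\Phi)+(BU,B\Phi)\big]+a_h(U,\Phi)+(Sh,B\Phi)=b_h(U,U,\Phi)+c_h(h_t,U,\Phi).\tag{4.4}
$$
The bracket is absolutely continuous, and its initial value is determined by the data. The terms $a_h$, $b_h$ and $c_h$ define elements of $L^2V'$.

To prove (4.4), it suffices by density to treat a test field $\Phi$. Take smooth $h^j\to h$ in $C_tC^1\cap L^2H^2\cap H^1L^2$. For large $j$, the field $W^j=P_{h^j}\Phi$ is allowed in (1.1). We have
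$$\partial_tW^j=-\operatorname{Curl}\big(z\,h^j_tW^j_1/h^j\big),$$
and this potential has compact support in $\Omega_h$. Integrate by parts in $\int u\cdot\partial_tW^j$ and let $j\to\infty$.

### 4.2 A linear estimate

Write $M_0=M_{h_0}$ and $a_0=a_{h_0}$. Let $\sigma\ge1$ and $\lambda=\sigma+i\tau$. Hats denote Fourier transforms in time, and all forms are extended sesquilinearly. Define
$$
\|\Phi\|_\lambda^2=|\lambda|\,\|\Phi\|^2+\|\Phi\|_V^2,\qquad
\|U\|_Y^2=\int\|\hat U\|_\lambda^2\,d\tau,\qquad
\|G\|_{\mathcal H}^2=\int|\lambda|\,\|\hat G\|^2d\tau .
$$
Uniformly in $\sigma$, the space $Y$ embeds in $H^{1/4}H^{1/2}$ and in $L^6L^2\cap L^2V$. Therefore
$$Y\subset L^4L^4\cap L^3X.\tag{4.5}$$

**Lemma 10.** Let $U\in L^2(\mathbb R;V)$ and $\eta\in L^2(\mathbb R;H^2)$ satisfy $(\partial_t+\sigma)\eta=BU=:\xi$. Suppose that, for almost every $\tau$ and all $\Phi\in V_2$,
$$\big|\lambda(M_0\hat U,\Phi)+a_0(\hat U,\Phi)+((\lambda+S/\lambda)\hat\xi,B\Phi)\big|\le F(\tau)\|\Phi\|_\lambda .$$
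Then $\|\hat U(\tau)\|_\lambda\lesssim F(\tau)$, and
$$\|\eta\|_{L^\infty H^2}+\|\xi\|_{L^4H^{1/4}}\lesssim\|F\|_{L^2}.$$

*Proof.* Note that $\hat\xi=\lambda\hat\eta\in H^2$. Taking $\Phi=\hat U$ and real parts gives $\|\hat U\|_V^2\lesssim F\|\hat U\|_\lambda$.

Let $\xi^+$ consist of the modes of $\hat\xi$ with $\kappa_k>|\lambda|$. By (4.1), $\|\mathcal R\xi^+\|_\lambda\lesssim\|\hat U\|_V$. Take $\Phi=\hat U-\mathcal R\xi^+$, multiply by $\bar\lambda/|\lambda|$, and take real parts. The beam term is nonnegative, since $|\lambda|-\kappa_k^2/|\lambda|\ge0$ on the remaining modes. Hence
$$|\lambda|\,\|\hat U\|^2\lesssim\|\hat U\|_V^2+F\|\hat U\|_\lambda .$$
The two inequalities give $\|\hat U\|_\lambda\lesssim F$.

Next take $\Phi=\mathcal R\phi$ with arbitrary $\phi$. Duality and (4.1) give
$$\sum_{k\ne0}m_k|\hat\xi_k|^2\lesssim F^2,\qquad m_k=\nu_k+\frac{|\lambda+\kappa_k^2/\lambda|^2}{\nu_k+|\lambda|/|k|}.$$

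If $|\lambda|>2\kappa_k$, then $m_k\gtrsim|\lambda|$. If $|\lambda|\le2\kappa_k$, use $|\lambda^2+\kappa_k^2|\ge\kappa_k\big||\tau|-\kappa_k\big|$ and $\nu_k\lesssim\kappa_k\lesssim|k|\nu_k$ to get
$$|\lambda|^2m_k\gtrsim\kappa_k^2\Big(\nu_k+\frac{(|\tau|-\kappa_k)^2}{\nu_k}\Big).$$
Thus $\int\kappa_k^2|\lambda|^{-2}m_k^{-1}\,d\tau\lesssim1$. By Cauchy–Schwarz,
$$\sum_k\Big(\int\kappa_k|\hat\eta_k|\,d\tau\Big)^2\lesssim\|F\|_{L^2}^2 .$$

This bounds $\eta$ in $L^\infty H^2$. It also bounds in $L^\infty L^2$ the part of $\xi$ with $|\lambda|\le2\kappa_k$. The other part is bounded in $H^{1/2}L^2$. Both parts are bounded in $L^2H^{1/2}$, and hence in $L^4H^{1/4}$ by interpolation and Sobolev embedding in time. ∎

We need a product estimate. Put $d_rG(t)=G(t+r)-G(t)$ and
$$[G]_\delta^2=\int_\delta^1\|d_rG\|_{L^2L^2}^2\frac{dr}{r^2}=\int\omega_\delta(\tau)\|\hat G\|^2d\tau .$$
Here $0\le\omega_\delta\lesssim|\tau|$, and $\|G\|_{\mathcal H}^2\simeq\sigma\|G\|_{L^2L^2}^2+[G]_0^2$. For a coefficient $a(t,x,s)$, put
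$$\{a\}=\sup_{r>0}r^{-4/7}\|d_ra\|_{L^7_tL^2_xL^\infty_s}.$$
The inequality $\|g\|_{H^1}\le\|g\|_{H^{1/4}}^{4/7}\|g\|_{H^2}^{3/7}$ gives
$$\{g\}+\{g_x\}\lesssim\|g\|_{L^\infty H^2}+\|g_t\|_{L^4H^{1/4}}.\tag{4.6}$$
If $a$ or $G$ vanishes for $|t|>2T$, then for all $\delta\ge0$,
$$[aG]_\delta\le\|a\|_{L^\infty}[G]_\delta+CT^{1/42}\{a\}\,\|G\|_{L^3X}.\tag{4.7}$$
Indeed, $d_r(aG)=a(\cdot+r)\,d_rG+(d_ra)G$. The second term is supported on a set of times of measure at most $8T$. Apply Hölder's inequality with $\frac12=\frac17+\frac13+\frac1{42}$, and use $\int_0^1r^{8/7-2}dr<\infty$.

Let $J=(-2T,2T)$ and $M(t)=M_{h(\min(|t|,2T))}$. As $T\to0$, we have $\|M-M_0\|_{L^\infty}\to0$, while $\{M\}$ stays bounded by (4.6). Choose $\theta\in C_c^\infty(J)$ equal to $1$ on $[-T,T]$, and put $\zeta=e^{-\sigma t}\theta$.

**Proposition 11.** Let $T$ be small. On $J$, let $U\in L^\infty L^2\cap L^2V$, $G\in L^2L^2$ and $f\in L^2V'$. Let $\eta\in L^\infty H^2$ have mean zero and satisfy $\eta_t=BU$. Assume $\zeta G\in\mathcal H$ and
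$$\frac d{dt}\big[(MU+G,\Phi)+(BU,B\Phi)\big]+a_0(U,\Phi)+(S\eta,B\Phi)=\langle f,\Phi\rangle\qquad(\Phi\in V_2).\tag{4.8}$$
Then the quantity
$$\mathcal N=\|\zeta U\|_Y+\|\zeta\eta\|_{L^\infty H^2}+\big\|\big(\zeta\eta_t,\ (\zeta\eta)_t,\ \sigma\zeta\eta\big)\big\|_{L^4H^{1/4}}$$
satisfies
$$\mathcal N\le C\big(\|\zeta G\|_{\mathcal H}+\|\zeta f\|_{Y'}\big)+\varrho_\sigma<\infty .$$
If $U,\eta,G$ vanish for $t<0$, then $\varrho_\sigma=O(\sigma e^{-\sigma T})$ as $\sigma\to\infty$ with $T$ fixed.

*Proof.* Set
$$U_\sigma=\zeta U+e^{-\sigma t}\theta'\mathcal R\eta,\qquad\eta_\sigma=\zeta\eta,\qquad G_\sigma=\zeta G+(M-M_0)\zeta U .$$
Then $(\partial_t+\sigma)\eta_\sigma=BU_\sigma$. These functions satisfy (4.8) on $\mathbb R$, with $M_0$ in place of $M$, with $\partial_t+\sigma$ in place of $d/dt$, and with right side $\zeta f+e^{-\sigma t}r$. Here
$$
\langle r,\Phi\rangle=\theta'\big[(MU+G,\Phi)+(BU,B\Phi)+a_0(\mathcal R\eta,\Phi)\big]+\frac d{dt}\Big(\theta'\big[(M_0\mathcal R\eta,\Phi)+(\eta,B\Phi)\big]\Big).
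$$
The function $r$ belongs to $L^2V'$ and does not depend on $\sigma$. Let $\varrho_\sigma$ be a large constant times
$$\|e^{-\sigma t}r\|_{L^2V'}+\|e^{-\sigma t}\theta'\mathcal R\eta\|_Y+\|e^{-\sigma t}\theta'\eta\|_{L^4H^{1/4}} .$$
This is finite. If $U,\eta,G$ vanish for $t<0$, these three functions are supported in $[T,2T]$, which gives the stated decay.

Apply Lemma 10 with $F=|\lambda|^{1/2}\|\hat G_\sigma\|+F_1$, where $\|F_1\|_{L^2}\lesssim\|\zeta f+e^{-\sigma t}r\|_{Y'}$. Square its pointwise estimate, multiply by $\omega_\delta/|\lambda|$, and integrate. Using (4.7), we find
$$[\zeta U]_\delta\le C\|M-M_0\|_{L^\infty}[\zeta U]_\delta+C',$$
where $C'$ is finite and independent of $\delta$. The left side is finite for $\delta>0$. Absorbing and letting $\delta\to0$ shows that $\zeta U\in Y$.

Now (4.5) and (4.7) give $\|(M-M_0)\zeta U\|_{\mathcal H}\le o(1)\|\zeta U\|_Y$ as $T\to0$, uniformly in $\sigma$. This term can be absorbed in the estimates of Lemma 10. Finally, $\eta_\sigma=(e^{-\sigma t}1_{t>0})*BU_\sigma$. Young's inequality therefore bounds $\sigma\eta_\sigma$ and $\partial_t\eta_\sigma$ by $BU_\sigma$ in $L^4H^{1/4}$. ∎

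### 4.3 Half a time derivative

**Lemma 12.** For every weak solution, $U=P_h^{-1}u$ agrees on some interval $[0,T_1]$ with a compactly supported element of $Y$.

*Proof.* Take $\sigma=1$. Define $h^*$ by its Fourier coefficients
$$h_k^*(t)=e^{-\nu_kt}\cos(\kappa_kt)\,h_{0,k}.$$
For $t\ge0$ and $j=1,2$,
$$|\partial_t^jh_k^*|\lesssim\kappa_k^je^{-\nu_kt}|h_{0,k}|,\qquad|(\partial_t^2+\kappa_k^2)h_k^*|\lesssim\nu_k\kappa_ke^{-\nu_kt}|h_{0,k}| .$$
By (4.1), the functional $\Phi\mapsto(h^*_{tt}+Sh^*,B\Phi)$ belongs to $L^2V'$. The field $U^*(t)=\mathcal Rh_t^*(|t|)$ belongs to $L^\infty L^2$, and
$$\|U^*\|_Y^2\lesssim\sum_{k\ne0}\Big(\kappa_k^2+\frac{\kappa_k^3}{|k|\nu_k}\Big)|h_{0,k}|^2\lesssim\|h_0\|_{H^2}^2 .$$

Put
$$U^\flat(t)=U(|t|)-U^*(t),\qquad\eta^\flat(t)=\operatorname{sgn}(t)\,(h-h^*)(|t|).$$
Since $h^*(0)=h_0$, we have $\eta_t^\flat=BU^\flat$ across $t=0$. By (4.4), this pair solves (4.8) with $G=MU^*$ and some $f\in L^2V'$. No Dirac mass appears, because the bracket in (4.8) is even and continuous.

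By (4.7), $\zeta G\in\mathcal H$. Proposition 11 gives $\zeta U^\flat\in Y$, which proves the lemma. ∎

### 4.4 End of the proof of Theorem 1

Let $(u^1,h^1)$ be the solution constructed in Section 3, and let $(u^2,h^2)$ be any weak solution with the same data. Both heights are positive near $t=0$. Take $T_1$ from Lemma 12 for $U^2$, and let $2T\le T_1$.

Put $U=U^1-U^2$ and $\eta=h^1-h^2$, extended by zero for $t<0$. The brackets in (4.4) have the same initial value. Hence (4.8) holds on $J$, with $M$ built from $h^1$ and with
$$
\begin{aligned}
G={}&(M_{h^1}-M_{h^2})U^2,\\
\langle f,\Phi\rangle={}&(a_0-a_{h^1})(U,\Phi)+(a_{h^2}-a_{h^1})(U^2,\Phi)\\
&+b_{h^1}(U^1,U^1,\Phi)-b_{h^2}(U^2,U^2,\Phi)+c_{h^1}(h^1_t,U^1,\Phi)-c_{h^2}(h^2_t,U^2,\Phi).
\end{aligned}
$$
Both $G$ and $f$ are zero for $t<0$. Below, $o(1)$ tends to zero as $T\to0$, uniformly in $\sigma\ge1$.

*The term $G$.* By the mean value formula, $G=\eta G_0+\eta_xG_1$. Each $G_j$ is $U^2$ multiplied by a smooth matrix function of $(s,h^1,h^2,h^1_x,h^2_x)$. By Lemma 12, (4.6) and (4.7), the $G_j$ extend from $[0,T_1]$ to fixed functions in $H^{1/2}L^2\cap L^3X$. So $\zeta G\in\mathcal H$ by (4.7), and $\mathcal N<\infty$ by Proposition 11.

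We have $\|\zeta\eta\|_{L^\infty H^{1/4}}\lesssim T^{3/4}\mathcal N$ and $\|\zeta\eta\|_{L^4H^{1/4}}\lesssim\mathcal N/\sigma$. Interpolation with $L^\infty H^2$ gives
$$\|\zeta\eta\|_{L^\infty C^1}\le o(1)\mathcal N,\qquad\|\zeta\eta\|_{L^7H^1}\lesssim\sigma^{-4/7}\mathcal N .$$
Therefore (4.6), (4.7) and Hölder's inequality give
$$[\zeta G]_0\le o(1)\mathcal N,\qquad\sqrt\sigma\,\|\zeta G\|_{L^2L^2}\lesssim\sigma^{1/2-4/7}T^{1/42}\mathcal N .$$
Thus $\|\zeta G\|_{\mathcal H}\le o(1)\mathcal N$.

*The term $f$.* Pair $\zeta f$ with $\Phi\in Y$. By (4.5), $\|\Phi\|_{L^2(J;X)}\lesssim T^{1/6}\|\Phi\|_Y$, and the same holds for $\zeta U$. By (4.3), the first term contributes at most $o(1)\mathcal N\|\Phi\|_Y$.

Expand the other differences using (4.2) and its Lipschitz version. Each resulting term is bounded by a product containing:

- one of $\|\zeta U\|_{L^2V}$, $\|\zeta U\|_{L^4L^4}$, $\|\zeta\eta\|_{L^\infty H^2}$, $\|\zeta\eta_t\|_{L^4L^4}$, each of which is $O(\mathcal N)$;
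- one of $\|\Phi\|_{L^2V}$, $\|\Phi\|_{L^4L^4}$, each of which is $O(\|\Phi\|_Y)$;
- one or two of the norms $\|U^i\|_{L^2V}$, $\|U^i\|_{L^4L^4}$, $\|h^i_t\|_{L^4L^4}$ over $(0,2T)$, each of which is $o(1)$.

Hence $\|\zeta f\|_{Y'}\le o(1)\mathcal N$.

*Conclusion.* Fix $T$ small enough to absorb both terms in Proposition 11. Then $\mathcal N\le C_T\sigma e^{-\sigma T}$. For $t<T$,
$$\|U\|_{L^2(0,t;V)}\le C_T\,\sigma e^{-\sigma(T-t)}\longrightarrow0\qquad(\sigma\to\infty).$$
So $U=0$ and $\eta=0$ on $[0,T]$.

Finally, suppose the solutions agree up to a time $t_0$ inside their common lifespan. Their common height at $t_0$ belongs to $H^2$, and it is positive because $h^1\ge c$. Equation (4.4) therefore holds for both solutions slightly beyond $t_0$, and the continuous brackets agree at $t_0$. These are the only properties of the initial time used above, so the solutions agree beyond $t_0$. They therefore agree throughout their common lifespan. ∎

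## References

[B1] M. Bukal, I. Kukavica, L. Li, B. Muha, *A no-contact result for a plate-fluid interaction system in dimension three*, arXiv:2510.09992.

[B2] M. Bukal, I. Kukavica, L. Li, B. Muha, *A global existence result on weak solutions for the 3D Navier–Stokes-plate system with no contact*, J. Nonlinear Sci. 36 (2026), 60.

[B3] M. Bukal, I. Kukavica, L. Li, B. Muha, *Exponential decay of solutions to a fluid-plate model with small initial data*, arXiv:2607.23756.

[CDEG] A. Chambolle, B. Desjardins, M. J. Esteban, C. Grandmont, *Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate*, J. Math. Fluid Mech. 7 (2005).

[CGH] J.-J. Casanova, C. Grandmont, M. Hillairet, *On an existence theory for a fluid-beam problem encompassing possible contacts*, J. Éc. polytech. Math. 8 (2021), 933–971; arXiv:1912.06396.

[G] C. Grandmont, *Existence of weak solutions for the unsteady interaction of a viscous fluid with an elastic plate*, SIAM J. Math. Anal. 40 (2008).

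[GGP] G. Guidoboni, M. Guidorzi, M. Padula, *Continuous dependence on initial data in fluid–structure motions*, J. Math. Fluid Mech. 14 (2012).

[GH] C. Grandmont, M. Hillairet, *Existence of global strong solutions to a beam–fluid interaction system*, Arch. Ration. Mech. Anal. 220 (2016), 1283–1333.

[GS] O. Glass, F. Sueur, *Uniqueness results for weak solutions of two-dimensional fluid-solid systems*, arXiv:1203.2894.

[L] Y. Liu, *Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam*, arXiv:2610.22090.

[SS] S. Schwarzacher, M. Sroczinski, *Weak-strong uniqueness for an elastic plate interacting with the Navier–Stokes equation*, arXiv:2003.04049.

[T] S. Trifunović, *Contact in fluid-plate interaction: formation and detachment*, arXiv:2505.10508.
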